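\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\cal A}}
\newcommand{\N}{{\cal N}}
\newcommand{\X}{{\cal X}}
\newcommand{\Lo}{{\cal L}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Pj}{{\mathbb P}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\proof}{\noindent{\bf Proof.~}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Characteristic varieties of line arrangements\\
with double and triple points}
\author{Claude}
\date{Autonomous unpublished manuscript}
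\maketitle

\begin{abstract}
We compute the cohomology of every rank one local system on the
complement of a complex line arrangement that has only double and triple
points. The first cohomology of a non-trivial local system is non-zero
exactly when the system comes from a 3-net, and its dimension is given by
the number of such nets. Hence the characteristic varieties of these
arrangements are determined by the intersection lattice, and the first
of them has no component missing the trivial character. The proof
attaches a generalized Cartan matrix to a holomorphic form on a cyclic
covering and studies the pencil defined by its affine blocks.
\end{abstract}

\section{Introduction}

The intersection lattice of a complex hyperplane arrangement determines
the cohomology algebra of the complement $M$ \cite{OS}, but not its
fundamental group \cite{R}. Between these two invariants lie the
characteristic varieties $\Sigma^k$. They consist of the characters of
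$\pi_1(M)$ whose local systems have first cohomology of dimension at
least $k$, and they govern the first Betti numbers of all finite abelian
coverings of $M$. Whether the lattice determines them is a long-standing
open problem; see \cite[Problems 3.14 and 3.15]{S2}, and \cite{S3} for
its present state. In this paper we solve the problem for arrangements
all of whose flats of codimension two have multiplicity two or three.
By the Lefschetz theorem it is enough to treat lines in $\Pj^2$. The
class includes Rybnikov's arrangements and the Weyl arrangements of types
$A$, $D$ and $E$.

Each $\Sigma^k$ is a finite union of subtori translated by torsion
characters \cite{A,BW}. The components through the trivial character
are combinatorial \cite{CS,LY} and are described by multinets \cite{FY}.
The difficulty lies in the other components. Suciu \cite{S1} found a
translated torus for an arrangement of eight lines with one quadruple
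point. There are also isolated points \cite{S2}, and translated tori that
do not come from pointed multinets \cite{LX}. Complete answers were
obtained when the multiple points are in special position, for instance
when they lie on two lines \cite{NR,Di,Ng}. These rest on comparison with
the Orlik--Solomon algebra, which fails at some characters of the
non-Fano arrangement. For arbitrary arrangements with double and triple
points the characters $(\lambda,\dots,\lambda)$, which compute the
cohomology of the Milnor fibre, were studied in \cite{L,DIM} and settled
by Papadima and Suciu \cite{PS}. To our knowledge the remaining
characters had not been treated.

Our answer is as follows. A 3-net $\N$ on a subarrangement defines a
two-dimensional torus $T_\N$ of characters; a triple point counts as a
net. If a character $t\ne1$ lies on exactly $\nu$ of these tori, then
$\nu\in\{0,1,3,4\}$ and
$$
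\dim H^1(M,\Lo_t)=
\begin{cases}
0&\text{if }\nu=0,\\
1&\text{if }\nu=1,\\
2&\text{if }\nu=3\text{ or }4
\end{cases}
$$
(Theorem \ref{main}). The theorem is in fact proved for any arrangement
and any character that is not resonant at a point of multiplicity
greater than three. Suciu's example shows that this restriction cannot be
dropped. For the excluded characters the problem of combinatorial
determination remains open.

The main tool comes from Libgober and Yuzvinsky \cite{LY}. To a set of
multiple points with incidence matrix $J$ they attached the matrix
$Q=J^tJ-E$, where all entries of $E$ are 1. They observed that a cocycle
of the Orlik--Solomon algebra lies in its null space, that Vinberg's
classification applies to its blocks, and that the affine blocks are
fibres of a pencil. A character far from the identity gives no such
cocycle, and we need a substitute. A holomorphic 1-form on the cyclic
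covering defined by $t$ selects a set of triple points, and the Hodge
index theorem shows that its matrix $Q$ is positive semidefinite. This
use of a holomorphic form is due to Xie, Yu and Zheng \cite{XYZ}, who
applied it to the Milnor fibre. Our new observation is that the vector
of exponents of $t$, {\it with $1/3$ subtracted from each entry}, lies in
the null space of $Q$. Unless this vector is zero there are two affine
blocks, hence a pencil, and the pencil turns out to be a net. If the
vector is zero, we are in the case settled in \cite{PS}.

The rest of the cohomology comes from lines along which the local system
is trivial. These are the inner unramified components of Artal
\cite{Ar}, who expressed their contribution through a twisted
intersection matrix. For characters of order at least three that matrix
suffices for our purposes. For order two we use the bound by cohomology
modulo 2 (cf. \cite{CO,Yo}) and show that it is attained.

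The paper is arranged as follows. Section 2 introduces nets and cyclic
coverings. In Section 3 we attach the matrix $Q$ to a holomorphic form,
and in Section 4 we study its affine blocks. Sections 5 and 6 deal with
inner lines and with characters of order two. Section 7 contains the main
theorem, its consequences for abelian coverings, and examples.

\section{Characters, nets and cyclic coverings}

In this section $\A=\{H_1,\dots,H_n\}$ is an arbitrary arrangement of
lines in the complex projective plane, $\ell_i$ is a linear form defining
$H_i$, and $M$ is the complement. We often write $i$ for $H_i$. A
{\it point} of $\A$ is a point lying on at least two of the lines. We
identify it with the set $X$ of lines through it, and call $|X|$ its
multiplicity.

The characters of $\pi_1(M)$ form the torus
$$T=\{t\in(\C^*)^n\mid t_1\cdots t_n=1\},$$
where $t_i$ is the value on a meridian of $H_i$. Let $\Lo_t$ be the local
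system of $t$, and put
$$h(t)=\dim H^1(M,\Lo_t),\qquad \Sigma^k=\{t\in T\mid h(t)\ge k\}.$$

\begin{definition}
A line $i$ is {\rm ramified} if $t_i\ne1$. The set of ramified lines is
denoted by $I=I(t)$. A point $X$ is {\rm resonant} if it meets $I$ and
$\prod_{i\in X}t_i=1$. The character $t$ is {\rm mild} if $t\neq1$ and
every resonant point has multiplicity at most 3.
\end{definition}

If $\A$ has only double and triple points, then every $t\ne1$ is mild.

\begin{definition}
A {\rm net} $\N$ in $\A$ is an unordered triple of disjoint non-empty
sets of lines $K_1,K_2,K_3$, called classes, with the following property:
a point lying on lines from two different classes lies on exactly one
line from each class. These points form the {\rm base locus}, and
$K_1\cup K_2\cup K_3$ is the {\rm support} of $\N$.
\end{definition}

A line of one class defines a bijection between the other two. So the
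classes have a common size $d$, there are $d^2$ base points, and each
line of the support contains $d$ of them. We allow $d=1$. Let $T_\N$ be
the torus of those $t$ that take a constant value $s_r$ on $K_r$, with
$s_1s_2s_3=1$, and equal 1 outside the support. Denote by $\nu(t)$ the
number of nets $\N$ with $t\in T_\N$. This function depends only on the
intersection lattice.

The first lemma is well known \cite{LY,FY}.

\begin{lemma}\label{pullback}
The forms $f_r=\prod_{i\in K_r}\ell_i$ of a net can be scaled so that
$f_1-f_2=f_3$. If $t\in T_\N$, then $h(t)\ge1$.
\end{lemma}

\proof
The curves $f_1=0$ and $f_2=0$ meet transversally in $d^2$ points, all on
$f_3=0$. Noether's theorem gives the linear relation. The local system
$\Lo_t$ is the pull-back under $f_1/f_2$ of a rank one local system on
$\Pj^1\setminus\{0,1,\infty\}$. The latter has non-zero $H^1$, since the
Euler characteristic is $-1$. The map is dominant, so the image of
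$\pi_1(M)$ has finite index, and the pull-back on $H^1$ is injective.
\qed

\begin{lemma}\label{unique}
If $t$ is not constant on $I(t)$, then there is at most one net with
support $I(t)$ whose torus contains $t$.
\end{lemma}

\proof
Given such a net, one of the values $s_r$ differs from the other two. So
$t$ has a level set $K\subset I$ of size $|I|/3$, and $K$ is a class of
every such net. Two lines of $I\setminus K$ belong to different classes
if and only if they meet on a line of $K$.
\qed

Now let $t$ have finite order $m\ge2$. It defines a connected cyclic
covering $\tilde M\to M$ with group $G$ of order $m$. Let $P'$ be the blow
up of $\Pj^2$ at all points lying on at least two ramified lines. Denote
by $C_X$ the exceptional curve over $X$ and by $L_i$ the proper preimage
of $H_i$. The monodromy of $\Lo_t$ around $C_X$ is $\prod_{i\in X}t_i$.
The branch divisor in $P'$ has normal crossings, so the normalization of
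$P'$ in $\tilde M$ has only cyclic quotient singularities. Let $Y$ be its
minimal resolution and $\pi:Y\to P'$ the projection. The group $G$ acts
on $Y$, and the curves contracted by $\pi$ are rational. Note that $Y$
does not depend on the unramified lines.

The space $H^1(M,\Lo_t)$ is the eigenspace of $H^1(\tilde M,\C)$ for a
faithful character $\chi$ of $G$. We introduce two further spaces.
\begin{itemize}
\item $\Omega(t)$ consists of the holomorphic 1-forms on $Y$ which,
viewed as multivalued forms on $M$, are multiplied by $t_i$ along a
meridian of $H_i$ for each $i$.
\item $R(t)$ is the $\chi$-eigenspace in the space of those complex
linear combinations of components of $Y\setminus\tilde M$ that have zero
class in $H^2(Y,\C)$.
\end{itemize}

\begin{lemma}\label{split}
$h(t)=\dim\Omega(t)+\dim\Omega(t^{-1})+\dim R(t)$.
\end{lemma}

\proof
Take $\chi$-eigenspaces in the exact sequence
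$$0\to H^1(Y,\C)\to H^1(\tilde M,\C)\to\bigoplus_D\C\,[D]\to H^2(Y,\C),$$
where $D$ runs over the components of $Y\setminus\tilde M$. By the Hodge
decomposition, the $\chi$-eigenspace of $H^1(Y,\C)$ is the sum of the
holomorphic $\chi$-eigenforms and the conjugates of the holomorphic
$\bar\chi$-eigenforms. These two spaces of holomorphic forms are
$\Omega(t)$ and $\Omega(t^{-1})$, in some order.
\qed

\section{The matrix of a holomorphic form}

In this section and the next, $t$ is a mild character of finite order $m$
and $\eta$ is a non-zero element of $\Omega(t)$. For $i\in I$ write
$$t_i=\exp(2\pi\sqrt{-1}\,a_i),\qquad 0<a_i<1.$$

We use the following terminology. Let $\theta=g(z)\,dz^m$ be a non-zero
rational $m$-differential on $\Pj^1$. Its {\it angle} at $z$ is
$\gamma_z=1+{\rm ord}_z(\theta)/m$. Since $\theta$ has degree $-2m$,
\begin{equation}\label{gauss}
\sum_{z\in\Pj^1}(1-\gamma_z)=2.
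\end{equation}
Under pull-back by a non-constant map, angles are multiplied by
ramification indices. The power $\eta^m$ is $G$-invariant, so it descends
to $P'$ and can be restricted to the curves $C_X$.

\begin{lemma}\label{restrict}
{\rm (i)} The form $\eta$ restricts to zero on every curve of $Y$ that
is contracted by $\pi$ or lies over a curve $L_i$ with $i\in I$.

{\rm (ii)} Suppose $\eta$ has a non-zero restriction to a curve over
$C_X$. Then $X$ consists of three ramified lines and
$\sum_{i\in X}a_i=1$. Moreover $\eta^m|_{C_X}$ has angle $a_i$ at
$C_X\cap L_i$ and angle 1 at all other points.
\end{lemma}

\proof
A holomorphic form restricts to zero on a rational curve. A curve
dominating a component of the branch divisor is fixed pointwise by some
$g\ne1$ in $G$. Since $g$ multiplies $\eta$ by a scalar different from 1,
the form restricts to zero on this curve too. This proves (i). It also
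shows that in (ii) the curve $C_X$ is not in the branch divisor. Hence
$X$ is resonant, and $|X|\le3$.

Let $i\in X\cap I$ and let $y=0$ be a local equation of $L_i$ at
$C_X\cap L_i$. There the covering is given by extracting a root of $y$.
As $\eta$ is holomorphic on $Y$ and has monodromy $t_i$, its restriction
is $y^{a_i-1}\,dy$ times a holomorphic function of $y$. So the angle at
this point lies in $a_i+\Z_{\ge0}$. At the other points of $C_X$ it lies
in $1+\Z_{\ge0}$. By (\ref{gauss}),
$$\sum_{i\in X\cap I}(1-a_i)=2+k,$$
where the integer $k\ge0$ is the total excess of the angles over these
minimal values. The sum has at most three terms, each less than 1. So it
has exactly three terms and $k=0$.
\qed

Consider the closed semipositive $(1,1)$-form
$\Theta=\sqrt{-1}\,\eta\wedge\bar\eta$ on $Y$. It satisfies
$\Theta\wedge\Theta=0$. Its integral over a curve vanishes if and only if
$\eta$ restricts to zero on that curve. Let $H$ be the pull-back to $P'$
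of a general line. Then $\Theta\cdot\pi^*H>0$, and we scale $\eta$ so
that this number is 1. Put
$$n_X=\Theta\cdot\pi^*C_X\ge0,\qquad \X=\X(\eta)=\{X\mid n_X>0\}.$$
The points of $\X$ are as in Lemma \ref{restrict}(ii). For $i\in I$ the
class of $L_i$ is $H-\sum_{X\ni i}C_X$, and $\Theta\cdot\pi^*L_i=0$ by
Lemma \ref{restrict}(i). Therefore
\begin{equation}\label{one}
\sum_{X\in\X,\ X\ni i}n_X=1\qquad(i\in I).
\end{equation}
In particular every ramified line contains a point of $\X$.

Following \cite{LY}, let $J$ be the $|\X|\times|I|$ incidence matrix of
$\X$, let $E$ be the $|I|\times|I|$ matrix with all entries 1, and put
$$Q=J^tJ-E.$$
An off-diagonal entry $Q_{ij}$ is 0 if $H_i\cap H_j\in\X$, and is $-1$
otherwise. The index sets of the indecomposable direct summands of $Q$
are called {\it blocks}. Lines from different blocks meet at points of
$\X$. The first assertion below is the argument of \cite[Section 3]{XYZ}
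in our setting.

\begin{proposition}\label{hodge}
The matrix $Q$ is positive semidefinite. If $u\in\R^I$ and $Qu=0$, then
\begin{equation}\label{null}
\sum_{i\in X}u_i=n_X\sum_{i\in I}u_i\qquad\text{for all }X\in\X.
\end{equation}
\end{proposition}

\proof
For $u\in\R^I$ consider the class
$$Z_u=\sum_{i\in I}u_i\Bigl(H-\sum_{X\in\X,\ X\ni i}C_X\Bigr)$$
on $P'$. We have $Z_u^2=-u^tQu$, and $\Theta\cdot\pi^*Z_u=0$ by
(\ref{one}). The class of $\Theta$ is non-zero and has square zero. By
the Hodge index theorem, the intersection form on its orthogonal
complement in $H^{1,1}(Y,\R)$ is negative semidefinite, and vanishes only
on the multiples of $[\Theta]$. Hence $u^tQu\ge0$.

If $Qu=0$, then $\pi^*Z_u=c[\Theta]$ for some $c$. Intersecting with
$\pi^*H$ and with $\pi^*C_X$ gives $m\sum_{i\in I}u_i=c$ and
$m\sum_{i\in X}u_i=c\,n_X$.
\qed

By Vinberg's classification \cite[Chapter 4]{Ka}, each block of $Q$ is
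therefore of one of two kinds. It is either {\it finite}, that is,
positive definite, or {\it affine}, that is, its null space is spanned by
a vector with positive entries. Applying (\ref{null}) to that vector, we
see that {\it every point of $\X$ meets every affine block}. Thus there
are at most three affine blocks.

Here is the main observation of the section.

\begin{proposition}\label{shift}
Define $x\in\R^I$ by $x_i=a_i-1/3$. Then $\sum_{i\in I}x_i=0$ and $Qx=0$.
\end{proposition}

\proof
By Lemma \ref{restrict}(ii), $Jx=0$. By (\ref{one}),
$$\sum_{i\in I}x_i=\sum_{X\in\X}n_X\sum_{i\in X}x_i=0.$$
So $Ex=0$ as well, and $Qx=0$.
\qed

\begin{corollary}\label{mean}
If $\Omega(t)\ne0$, then $\sum_{i\in I}a_i=|I|/3$ and $\Omega(t^{-1})=0$.
Moreover $a_i=1/3$ on every finite block. If some $a_i$ differs from
$1/3$, then $Q$ has at least two affine blocks.
\end{corollary}

\proof
The exponents of $t^{-1}$ are $1-a_i$ and have sum $2|I|/3$, so
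$\Omega(t^{-1})=0$. A null vector of $Q$ vanishes on the finite blocks
and has constant sign on each affine block. If it is non-zero and its
entries sum to zero, it must be non-zero on two affine blocks.
\qed

\section{Affine blocks and pencils}

We keep the notation of Section 3. Our aim is to show that two affine
blocks force a net.

\begin{lemma}\label{three}
Suppose $I$ is partitioned into sets $K_1,K_2,K_3$, each a union of
blocks, and every point of $\X$ meets all three. Then these sets form a
net with base locus $\X$, and their characteristic vectors lie in the
null space of $Q$.
\end{lemma}

\proof
Lines from different sets meet at points of $\X$. Each such point
consists of three lines, one from each set. So we have a net with base
locus $\X$. Let $d$ be the size of the classes and $u$ the characteristic
vector of one of them. All entries of $Ju$ are 1, and each line contains
$d$ points of $\X$. So all entries of $J^tJu$ and of $Eu$ equal $d$.
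\qed

\begin{proposition}\label{nottwo}
The number of affine blocks of $Q$ is not equal to two.
\end{proposition}

\proof
Suppose $K_1$ and $K_2$ are the only affine blocks. We construct a
pencil, show that $\eta$ comes from its base, and then examine the pencil
on the exceptional curves.

\medskip
\noindent{\it The pencil.}
Choose positive integers $u_i$, $i\in K_1\cup K_2$, that form a null
vector on each of the two blocks, have the same sum on both, and have
greatest common divisor 1. By (\ref{null}), for $X\in\X$ we have
$$\sum_{i\in X\cap K_1}u_i=\sum_{i\in X\cap K_2}u_i=:e_X>0.$$
Let $P$ be the blow up of $\Pj^2$ at $\X$. We use the letters $L_i$ and
$C_X$ also for the corresponding curves on $P$. The divisors
$Z_r=\sum_{i\in K_r}u_iL_i$, $r=1,2$, on $P$ are connected, disjoint and
linearly equivalent. Put $F_r=\prod_{i\in K_r}\ell_i^{u_i}$. Then
$\phi=F_1/F_2$ is a morphism $P\to\Pj^1$ with fibres $Z_1$ over 0 and
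$Z_2$ over $\infty$. Its degree on $C_X$ is $e_X$.

The general fibre of $\phi$ is irreducible. Indeed, in the Stein
factorization of $\phi$ the intermediate curve is rational. The finite
map has a single zero and a single pole, because $Z_1$ and $Z_2$ are
connected. So it is $z\mapsto z^k$, and $k$ divides every $u_i$. Hence
$k=1$.

\medskip
\noindent{\it Descent of the form.}
By (\ref{one}), $\Theta$ has integral zero over the preimage in $Y$ of a
fibre of $\phi$. So $\eta$ vanishes along the fibres, and
$\eta=g\,d\phi$ for a rational function $g$ on $Y$. The function $g^m$ is
$G$-invariant. Since $d\eta=0$, we have $dg\wedge d\phi=0$, so $g^m$ is
constant on the general fibre of $\phi$. Therefore $\eta^m=\phi^*\theta$
for a rational $m$-differential $\theta$ on $\Pj^1$.

Let $\gamma_z$ be the angles of $\theta$. Each $C_X$, $X\in\X$, maps
onto $\Pj^1$, so $0<\gamma_z\le1$ for all $z$ by Lemma
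\ref{restrict}(ii). By (\ref{gauss}) there is a point $z_0\ne0,\infty$
with $\gamma_{z_0}<1$. Fix one.

\medskip
\noindent{\it The two types of points.}
Each $X\in\X$ meets both $K_1$ and $K_2$. There are two possibilities.

(a) The point $X$ contains one line of $K_1$, one line of $K_2$, and a
line $j$ of a finite block. Then $\phi|_{C_X}$ has a single zero and a
single pole, so it is unramified over $z_0$. Every preimage of $z_0$ thus
has angle $\gamma_{z_0}<1$, and can only be the point $C_X\cap L_j$.
Hence $\gamma_{z_0}=a_j=1/3$, by Corollary \ref{mean}.

(b) All three lines of $X$ lie in $K_1\cup K_2$. Then the three points of
$C_X$ with angle less than 1 are the zeros and poles of $\phi|_{C_X}$.
They contribute $2e_X-3$ to the total ramification $2e_X-2$. So there is
exactly one more ramification point, and it has index 2. Every preimage
of $z_0$ has angle 1, hence ramification index $1/\gamma_{z_0}>1$. It
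follows that $z_0$ has a single preimage, $e_X=2$ and $\gamma_{z_0}=1/2$.

The two values of $\gamma_{z_0}$ differ, so all points of $\X$ have the
same type.

\medskip
\noindent{\it Conclusion.}
Suppose all points have type (a), and let $K_3$ be the union of the
finite blocks. By Lemma \ref{three} the characteristic vector of $K_3$ is
a null vector of $Q$. This is impossible, as finite blocks are positive
definite.

Suppose all points have type (b). Every ramified line contains a point of
$\X$, so $I=K_1\cup K_2$. As $e_X=2$, at each point of $\X$ the weights
$u_i$ are $1,1$ in one block and 2 in the other. Thus
$\{u_i,u_j\}=\{1,2\}$ for all $i\in K_1$ and $j\in K_2$. So $u$ equals 2
on one of the blocks, and after interchanging them we may assume that
$F_2$ is a square.

Let $C$ be a component of multiplicity $\mu$ of the plane curve
$F_1-z_0F_2=0$. It is not a ramified line, so the covering is
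unramified over its general point. The differential $\theta$ has order
$-m/2$ at $z_0$, so $g$ has order $-\mu/2$ along a curve over $C$. Hence
$\mu$ is even, and $F_1-z_0F_2$ is a square too. Then $\phi-z_0$ is the
square of a rational function, and the general fibre of $\phi$ is
reducible. This is a contradiction.
\qed

\begin{theorem}\label{forms}
Let $t$ be a mild character of finite order with $\Omega(t)\ne0$. Suppose
that not all $a_i$ equal $1/3$. Then $t\in T_\N$ for a net $\N$ with
support $I(t)$, and $\dim\Omega(t)=1$.
\end{theorem}

\proof
Take a non-zero $\eta\in\Omega(t)$. By Corollary \ref{mean} and
Proposition \ref{nottwo}, $Q$ has three affine blocks. Every point of
$\X$ consists of one line from each of them, and every ramified line
contains such a point. So there are no other blocks. By Lemma
\ref{three} the blocks form a net $\N$ with base locus $\X(\eta)$, and
their characteristic vectors span the null space of $Q$. By Proposition
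\ref{shift}, $a_i$ is constant on each class. The three values sum to 1,
so $t\in T_\N$.

The $a_i$ have mean $1/3$ and are not all equal to $1/3$, so $t$ is not
constant on $I$. By Lemma \ref{unique}, $\N$ does not depend on $\eta$.
Fix a base point $X$ and a curve of $Y$ over $C_X$. Every non-zero
element of $\Omega(t)$ has a non-zero restriction to this curve. By Lemma
\ref{restrict}(ii), the ratio of two such restrictions is a function on
$C_X$ without zeros or poles, hence a constant. So $\dim\Omega(t)=1$.
\qed

\section{Inner lines}

In this section $t$ is again a mild character of finite order, and we
study $R(t)$. Following \cite{Ar}, call an unramified line $j$
{\it inner} if $\prod_{i\in X}t_i=1$ for every point $X$ on it.

Let $j$ be inner. Any point of $H_j$ that meets $I$ is resonant. Since
$t$ is mild, it has the form $\{j,i,i'\}$ with $i,i'\in I$ and
$t_it_{i'}=1$. Thus $H_j$ divides $I$ into pairs. If an inner line
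exists, then
\begin{equation}\label{half}
|I|=2b,\qquad \sum_{i\in I}a_i=b
\end{equation}
for an integer $b\geq1$. Two inner lines cannot meet on a ramified line.
So for distinct inner lines $j,k$ we have $L_j^2=1-b$ and
$L_j\cdot L_k=1$ on $P'$.

\begin{lemma}\label{perron}
A non-zero element of $R(t)$ involves curves over at least $b$ inner
lines. In particular $R(t)=0$ if there are no inner lines.
\end{lemma}

\proof
Let $0\ne\Delta\in R(t)$. Since $\chi$ is faithful, a curve with
non-trivial stabilizer in $G$ has coefficient 0 in $\Delta$. This applies
to the curves dominating a ramified line. It also applies to those
dominating an unramified line that is not inner, or a curve $C_X$ with
$X$ resonant, because the restricted covering has non-trivial local
monodromy in these cases.

The curves contracted by $Y\to\Pj^2$ have a negative definite
intersection matrix. So $\Delta$ cannot be supported on them, and it
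involves a curve over an inner line. The coefficients of the curves over
an inner line $j$ have a common absolute value $r_j$. Choose $j$ with
$r_j$ maximal.

The curve $L_j$ is simply connected and disjoint from the branch divisor.
So its preimage consists of $m$ disjoint copies of it, and $\pi$ is
\'etale near them. Let $D$ be one of the copies. Then $D^2=1-b$. For each
inner line $k\ne j$, exactly one curve over $L_k$ meets $D$, and it does
so transversally at one point. All other components of
$Y\setminus\tilde M$ that meet $D$ have coefficient 0 in $\Delta$. Now
$\Delta\cdot D=0$ gives
$$(b-1)\,r_j\le\sum_{k\ne j}r_k.$$
Hence at least $b-1$ of the numbers $r_k$ with $k\ne j$ are non-zero.
\qed

\begin{proposition}\label{inner}
Let $t$ be mild of finite order $m\ge3$, and suppose $R(t)\ne0$. Then
$\dim R(t)=1$ and $t\in T_\N$ for some net $\N$.
\end{proposition}

\proof
Since $m\ge3$, the character takes a value $\lambda\ne\pm1$ on some line.
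Put
$$K_1=\{i\mid t_i=\lambda\},\qquad K_2=\{i\mid t_i=\lambda^{-1}\},$$
and let $K_3$ be the set of inner lines. By Lemma \ref{perron},
$|K_3|\ge b$. Each inner line defines a bijection between $K_1$ and
$K_2$, so these sets have a common size $d\le b$. Each inner line
accounts for $d$ of the $d^2$ pairs in $K_1\times K_2$, and different
inner lines account for different pairs. So $|K_3|\le d$.

It follows that $|K_3|=d=b$. Then $I=K_1\cup K_2$, and every pair in
$K_1\times K_2$ meets on an inner line. Thus $K_1,K_2,K_3$ is a net, and
its torus contains $t$. By Lemma \ref{perron}, a non-zero element of
$R(t)$ involves all $b$ inner lines. So the coefficient of one fixed curve
over an inner line is an injective linear function on $R(t)$.
\qed

\section{Characters of order two}

In this section $t$ is mild of order two. We identify $H^1(M,\F_2)$ with
the space of vectors in $\F_2^n$ with zero sum. The double covering
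$\tilde M\to M$ is classified by the characteristic vector $\varepsilon$
of $I$. Put
$$Z=\{c\in H^1(M,\F_2)\mid \varepsilon\cup c=0\},\qquad \beta=\dim Z-1.$$
In the Orlik--Solomon algebra, $\varepsilon\cup c=0$ means that for every
point $X$
\begin{equation}\label{cocycle}
\Bigl(\sum_{k\in X}\varepsilon_k\Bigr)c_i=
\Bigl(\sum_{k\in X}c_k\Bigr)\varepsilon_i\qquad\text{for all }i\in X
\end{equation}
(see \cite[Section 3]{LY}; the computation is valid over any field). Fix
$i_0\in I$ and let $V=\{c\in Z\mid c_{i_0}=0\}$. This is a complement of
$\F_2\varepsilon$ in $Z$, so $\dim V=\beta$.

\begin{lemma}\label{modtwo}
For a non-zero $c\in V$ the sets
$$K_1=\{i\in I\mid c_i=1\},\quad K_2=I\setminus K_1,\quad
K_3=\{j\notin I\mid c_j=1\}$$
form a net. This gives a bijection between $V\setminus\{0\}$ and the nets
whose tori contain $t$. In particular $\nu(t)=2^\beta-1$.
\end{lemma}

\proof
Let $X$ be a point that meets $I$. If $|X\cap I|$ is odd, then
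(\ref{cocycle}) says that $c$ is a multiple of $\varepsilon$ on $X$. So
$X$ meets only one of the three sets. If $|X\cap I|$ is even, then $X$ is
resonant. It consists of two ramified lines and at most one other line,
and (\ref{cocycle}) says that $\sum_{k\in X}c_k=0$. So $X$ either meets
only one of the sets or contains exactly one line of each. The set $K_2$
contains $i_0$, and $K_1\cup K_3$ is non-empty. Hence all three sets are
non-empty and they form a net. Its torus contains $t$.

Conversely, let $t\in T_\N$. Then two classes of $\N$ have union $I$. Let
$K_2$ be the class containing $i_0$, and let $c$ be the characteristic
vector of the union of the other two. At a base point both sums in
(\ref{cocycle}) vanish. On any other point, $c$ and $\varepsilon$ are
multiples of the characteristic vector of one class, so (\ref{cocycle})
holds again. Thus $c\in V$.
\qed

\begin{theorem}\label{ordertwo}
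For a mild character of order two, $h(t)=\beta\le2$.
\end{theorem}

\proof
The transfer sequence of the double covering, with coefficients in
$\F_2$, contains
$$H^0(M)\stackrel{\varepsilon}{\longrightarrow}H^1(M)\to H^1(\tilde M)\to
H^1(M)\stackrel{\varepsilon}{\longrightarrow}H^2(M).$$
It gives $\dim H^1(\tilde M,\F_2)=n-1+\beta$. On the other hand
$\dim H^1(\tilde M,\C)=n-1+h(t)$. Hence $h(t)\le\beta$.

To prove equality we construct classes in $W=H^1(M,\Lo_t)$, the
anti-invariant part of $H^1(\tilde M,\C)$. The covering extends to an
\'etale covering of the complement of the ramified lines. For each
$j\notin I$ choose a component of the preimage of $H_j$ in it, and let
$\res_j:W\to\C$ be the residue along this component.

Let $c\in V\setminus\{0\}$, and let $f_1-f_2=f_3$ be the forms of its
net. Since $I=K_1\cup K_2$, the function $\sigma=\sqrt{f_1/f_2}$ is
single-valued and anti-invariant on the covering. Also
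$\sigma^2-1=f_3/f_2$. So
$$w_c=d\log\frac{\sigma-1}{\sigma+1}$$
defines an element of $W$, and for $j\notin I$
\begin{equation}\label{residue}
\res_j(w_c)=\pm1\ \text{ if }c_j=1,\qquad \res_j(w_c)=0\ \text{ if }c_j=0.
\end{equation}
A non-zero element of $V$ is non-zero outside $I$, because $K_3$ is
non-empty. So if $c^1,\dots,c^k\in V$ are linearly independent, the
integer matrix $(\res_j(w_{c^s}))$ has an odd minor of order $k$. Then
$w_{c^1},\dots,w_{c^k}$ are linearly independent. Hence $h(t)=\beta$.

It remains to show that $\beta\le2$. Each line $i$ defines a functional
$\lambda_i\in V^*$ by $\lambda_i(c)=c_i$. We claim that every non-zero
$u\in V^*$ equals $\lambda_j$ for some $j\notin I$. For $c\ne0$ we have
$\sum_{i\in I}(-1)^{c_i}=|K_2|-|K_1|=0$. By Fourier inversion, the
functionals $\lambda_i$, $i\in I$, are equidistributed in $V^*$. So
$u=\lambda_i$ for some $i\in I$. The lines $i$ and $i_0$ lie in different
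classes of the net of any $c$ with $u(c)=1$. Hence they meet in a point
$\{i_0,i,j\}$ with $j\notin I$. At this point (\ref{cocycle}) gives
$\lambda_j=\lambda_i$, which proves the claim.

Suppose $\beta\ge3$, and let $U\subset V^*$ be a three-dimensional
subspace. For each non-zero $u\in U$ choose $j\notin I$ with
$\lambda_j=u$, and put $\rho_u=\res_j\in W^*$. By (\ref{residue}),
$\rho_u(w_c)=0$ if and only if $u(c)=0$. The seven functionals $\rho_u$
vanish on all $w_c$ with $0\ne c\in U^\perp$, and these classes span a
space of dimension at least $\beta-3$. So the $\rho_u$ span a space of
dimension at most 3.

For each two-dimensional $U'\subset U$ there is $c\in V$ that vanishes on
$U'$ and not on $U$. Then $\rho_u(w_c)=0$ exactly for $u\in U'$. It
follows that three of the $\rho_u$ are linearly dependent over $\C$ if
and only if their indices are linearly dependent over $\F_2$. This is a
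complex realization of the Fano plane, which does not exist.
\qed

\section{Characteristic varieties}

We need two published results.

\medskip
\noindent{\bf Theorem (BW)} \cite[Theorem 1.1]{BW}. {\it Each $\Sigma^k$
is a finite union of subtori of $T$ translated by characters of finite
order.}

\medskip
\noindent{\bf Theorem (PS)} \cite[Theorem 1.6]{PS}. {\it Suppose that
$3$ divides $n$ and that $\A$ has no point of multiplicity $3r$ with
$r>1$. Let $\beta_3+1$ be the dimension of the space of vectors in
$\F_3^n$ that have zero sum on each triple point and are constant on each
other point. If $\omega$ is a primitive cube root of unity, then
$h(\omega,\dots,\omega)=\beta_3\le2$.}

\medskip
Three elements of $\F_3$ have zero sum when they are all equal or all
distinct. So the non-constant vectors in Theorem (PS) are the nets with
support $\A$, with their classes labelled by $\F_3$. The number of these
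nets is $(3^{\beta_3+1}-3)/6$, which is 0, 1 or 4 for $\beta_3=0,1,2$.

We can now prove the main result.

\begin{theorem}\label{main}
Let $\A$ be any line arrangement and let $t$ be a mild character. Then
one of the following holds:

{\rm (i)} $\nu(t)=0$ and $h(t)=0$;

{\rm (ii)} $\nu(t)=1$ and $h(t)=1$;

{\rm (iii)} $t$ has order 2, $\nu(t)=3$ and $h(t)=2$;

{\rm (iv)} $t$ has order 3, $\nu(t)=4$ and $h(t)=2$.
\end{theorem}

\proof
We first reduce to characters of finite order. Consider the finitely many
sets $\Sigma^k$, $T_\N$, $\{s\mid s_i=1\}$,
$\{s\mid\prod_{i\in X}s_i=1\}$, $\{s\mid s^2=1\}$ and $\{s\mid s^3=1\}$.
By Theorem (BW), each is a finite union of torsion-translated subtori.
Let $S$ be the smallest torsion-translated subtorus containing $t$. Those
of our sets that contain $t$ contain $S$, and the others meet $S$ in
proper closed subsets. Torsion points are Zariski dense in $S$. So some
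torsion point belongs to exactly the same sets as $t$, and we may replace
$t$ by it.

For order two the theorem follows from Lemma \ref{modtwo} and Theorem
\ref{ordertwo}. Let the order be at least 3.

Suppose first that there is an inner line. By (\ref{half}) and Corollary
\ref{mean}, $\Omega(t)=\Omega(t^{-1})=0$. By Lemma \ref{split} and
Proposition \ref{inner}, $h(t)\le1$, and $h(t)=1$ implies $\nu(t)\ge1$.
The converse implication is Lemma \ref{pullback}. It remains to check
that $\nu(t)\le1$. Let $t\in T_\N$. If all $s_r\ne1$, then
$\sum_{i\in I}a_i$ is $|I|/3$ or $2|I|/3$, contrary to (\ref{half}). So
the $s_r$ are $\lambda,\lambda^{-1},1$ with $\lambda\ne\pm1$. Two classes
of $\N$ are then level sets of $t$. The base points are resonant, hence
triple, so these two classes determine the third.

Suppose now that there is no inner line. Then $R(t)=0$ by Lemma
\ref{perron}. Every net with $t\in T_\N$ has support $I$, because a class
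with $s_r=1$ would consist of inner lines. By Lemma \ref{split},
$$h(t)=\dim\Omega(t)+\dim\Omega(t^{-1}),$$
and this number does not change when the unramified lines are deleted.

If $t$ is constant on $I$ and its value is a cube root of unity, apply
Theorem (PS) to the arrangement of ramified lines. This is permitted,
since a point on exactly $3r$ ramified lines is resonant. We obtain (i),
(ii) or (iv).

In the remaining case $\nu(t)\le1$. This follows from Lemma \ref{unique},
as a character in $T_\N$ that is constant on the support takes there a
cube root of unity as its value. If $h(t)\ne0$, then after replacing $t$
by $t^{-1}$ if necessary we have $\Omega(t)\ne0$. Corollary \ref{mean}
and Theorem \ref{forms} give $h(t)=1$ and $\nu(t)=1$. If $h(t)=0$, then
$\nu(t)=0$ by Lemma \ref{pullback}.
\qed

\begin{corollary}\label{triple}
Let $\A$ have only double and triple points. Then, apart from the trivial
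character,

{\rm (i)} $\Sigma^1$ is the union of the two-dimensional tori $T_\N$;

{\rm (ii)} $\Sigma^2$ is the set of points lying on more than one of
these tori, and all of its points have order 2 or 3;

{\rm (iii)} $\Sigma^3$ is empty.

\noindent The intersection lattice determines $\dim H^p(M,\Lo_t)$ for all
$p$ and all $t$.
\end{corollary}

\proof
Every $t\ne1$ is mild, so (i)--(iii) restate Theorem \ref{main}. For
$t\ne1$ the space $H^0(M,\Lo_t)$ is zero and
$\dim H^2(M,\Lo_t)=e(M)+h(t)$. The Euler characteristic $e(M)$ and the
Betti numbers of $M$ are combinatorial.
\qed

A generic plane section of a projective hyperplane arrangement has the
same fundamental group, and its points correspond to the flats of
codimension two. So Theorem \ref{main} and statements (i)--(iii) of the
corollary hold in any dimension, with these flats in place of points.

For arbitrary arrangements the theorem restricts the position of the
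remaining components.

\begin{corollary}
Let $W$ be a component of $\Sigma^1$, possibly a single point, that does
not contain the trivial character. Then there is a point $X$ of
multiplicity at least 4 such that $\prod_{i\in X}t_i=1$ for all $t\in W$.
\end{corollary}

\proof
The tori $T_\N$ lie in $\Sigma^1$ and contain 1, so $W$ is contained in
none of them. Hence a general $t\in W$ has $\nu(t)=0$ and $h(t)>0$, and
it cannot be mild. There are finitely many points $X$, and $W$ is
irreducible.
\qed

Next we turn to coverings. Let $M_N\to M$ be the covering with group
$H_1(M,\Z/N)$. Its smooth projective models are Hirzebruch's surfaces
\cite{H}; denote their irregularity by $q_N$.

\begin{corollary}\label{covers}
Let $\A$ have only double and triple points. Then the first Betti number
of every finite abelian covering of $M$ is determined by the lattice and
the homomorphism defining the covering. More precisely, let $\tau$ be the
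number of nets in $\A$. For $p=2,3$ let $\kappa_p$ be the number of
points of order $p$ in $\Sigma^2$ if $p$ divides $N$, and 0 otherwise.
Then
$$b_1(M_N)=n-1+\tau(N^2-1)-\kappa_2-2\kappa_3,\qquad
q_N=\tau\binom{N-1}{2}-\kappa_3.$$
\end{corollary}

\proof
The first Betti number of a finite abelian covering is the sum of $h(t)$
over the characters of its group. Each $T_\N$ contains $N^2-1$
non-trivial characters with $t^N=1$. The difference $\nu(t)-h(t)$ is 1 in
case (iii) of Theorem \ref{main}, is 2 in case (iv), and is 0 otherwise.
This gives the first formula.

Holomorphic 1-forms are birational invariants. So $2q_N$ is the sum of
$\dim\Omega(t)+\dim\Omega(t^{-1})$ over all $t\ne1$ with $t^N=1$. By
Corollary \ref{mean} and the proof of Theorem \ref{main}, this term
equals $h(t)$ if $t$ lies in some $T_\N$ with all $s_r\ne1$, and is zero
otherwise. Each torus contains $(N-1)(N-2)$ such characters, and those of
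case (iv) are counted four times instead of two.
\qed

\begin{example}
{\rm The non-Fano arrangement consists of four general lines and the
three diagonals of their quadrilateral. The character equal to $-1$ on
the four lines and 1 on the diagonals gives case (iii). The dual Hesse
arrangement $(x^3-y^3)(y^3-z^3)(z^3-x^3)=0$ has 12 triple points and four
more nets, each supported on all nine lines. Its constant characters of
order 3 give case (iv). Here $\tau=16$ and $q_5=96$. For the braid
arrangement of six lines, $\tau=5$ and $q_5=30$. Both irregularities
agree with Ishida's computation \cite{I}.}
\end{example}

\begin{example}
{\rm Let $\A$ be a Weyl arrangement of type $A$, $D$ or $E$, with roots
of square length 2. We list its nets. Roots from different classes span a
subsystem $A_2$, so they have product $\pm1$. The reflection in a root of
one class interchanges the other two classes. It preserves the first
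class too, since that class is obtained by reflecting the second in the
third. So the support is an irreducible root subsystem.

Two roots of one class are orthogonal. Otherwise the class would contain
three roots with zero sum, and a root of another class would have odd
product with each of them. Bessel's inequality now gives $d\le4$. Hence
the support has type $A_2$, $A_3$ or $D_4$. Each such subsystem carries
exactly one net, whose classes are the maximal sets of mutually
orthogonal positive roots.

A union of two classes determines the net, so different tori meet only at
1. Thus $h(t)\le1$ for all $t\ne1$. The system $E_8$ has 1120 subsystems
$A_2$, 7560 subsystems $A_3$ and 3150 subsystems $D_4$. Its variety
$\Sigma^1$ is therefore a union of 11830 two-dimensional tori, and has no
other components.}
\end{example}

\begin{remark}
{\rm Theorem \ref{main} fails without mildness. The arrangement of
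\cite{S1} has six triple points and one quadruple point, and its
$\Sigma^1$ has a one-dimensional component missing 1. In our argument the
obstacle appears in Proposition \ref{shift}. At a resonant quadruple
point the exponents of a holomorphic form sum to 1 or 2, so $Jx$ is no
longer zero. Proposition \ref{hodge} remains true, but it need not
produce an affine block. We do not know whether the lattice determines
$\Sigma^1$ for all arrangements with points of multiplicity at most
four.}
\end{remark}

\end{document}
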